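\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,mathrsfs}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\,\mathrm{d}}
\allowdisplaybreaks

\title[Condensation for subcubic dispersion relations]{Finite time condensation for 4-wave kinetic equations with subcubic dispersion relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Staffilani and Tran proved that radial solutions of the 4-wave kinetic equation in $\mathbb R^3$ condense in finite time, for dispersion relations modeled on $|k|^\alpha$, $1<\alpha\le2$, and for initial data concentrated near the origin. We prove that every nonzero radial function of finite mass and energy leads to condensation. This holds for their whole class of dispersion relations, and for $\omega=|k|^\alpha$ with $1\le\alpha<3$. Moreover, the set of all non-condensation times has finite measure, and the mass outside the condensate belongs to $L^s(0,\infty)$ exactly when $s>2$. For $\alpha>2$ the usual monotonicity of convex test functions is not available. We replace it by showing that the moments of order slightly less than one decrease.
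\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wave turbulence theory gives a statistical description of weakly nonlinear waves by means of kinetic equations for the wave spectrum. One of its predictions is that 4-wave interactions carry mass towards low frequencies, where it may accumulate in the zero mode. The physical background can be found in \cite{ZLF,Naz}.

We study this prediction for radial solutions of
\begin{equation}\label{4wave}
\begin{aligned}
\partial_tf\ =\ \iiint_{\mathbb R^9}&\delta(k+k_1-k_2-k_3)\,\delta(\omega+\omega_1-\omega_2-\omega_3)\\
&\times[f_2f_3(f_1+f)-ff_1(f_2+f_3)]\dd k_1\dd k_2\dd k_3,\qquad f(0)=f_0,
\end{aligned}
\end{equation}
where $f_i=f(t,k_i)$ and $\omega_i=\omega(k_i)$.

For $\omega=|k|^2$, Escobedo and Vel\'azquez \cite{EV1,EV2} showed that a Dirac mass forms at the origin in finite time if the datum is sufficiently concentrated there. They also constructed measure solutions that approach the origin without ever condensing \cite{EV2}. Staffilani and Tran treated a class of convex dispersion relations containing $|k|^\alpha$, $1<\alpha\le2$. They proved the transfer of energy to infinity in \cite{ST1}, and finite time condensation, under a weaker concentration hypothesis, in \cite{ST2}. In \cite{ST2} the case $\alpha>2$ is left open, and condensation is not expected for $\alpha=1$.

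More recently, Luo and Liu \cite{LL2} considered $\omega=|k|^2$ with an additional kernel $(\omega\omega_1\omega_2\omega_3)^\beta$. For $0<\beta<1/4$, they proved that the solutions obtained from their approximation scheme condense whenever the datum has a nonzero absolutely continuous part. For the related Boltzmann--Nordheim equation, see \cite{Lu1,Lu2,EV1,CL,LL1}. The local theory of \eqref{4wave} is developed in \cite{GIT} and, for $\omega=|k|^\alpha$ with $1\le\alpha\le5$, in \cite{Zhu}.

In this paper we improve the main theorem of \cite{ST2} in three ways.
\begin{itemize}
\item No concentration is required. Every nonzero radial $f_0\ge0$ of finite mass and energy leads to condensation, for every weak solution.
\item All exponents $1\le\alpha<3$ are covered. These are exactly the convex powers for which the Rayleigh--Jeans equilibrium $1/\omega$ has finite mass near the origin.
\item The entire set of non-condensation times has finite measure, and we determine the integrability in time of the mass outside the condensate.
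\end{itemize}
We do not decide what happens for $\alpha\ge3$; see Remark \ref{Rem:Open}.

The main difficulty is the range $2<\alpha<3$. The proofs in \cite{EV2,ST2,LL2} use the fact that the symmetrized collision integrand is nonnegative for every convex test function. This is false for $\alpha>2$, where waves of high frequency can remove mass from low frequencies. We show that, for suitable test functions, positivity is recovered after integration. If the smallest of the three interacting frequencies is frozen, the quadratic form in the other two is nonnegative on nonnegative measures. The sign is decided by the integral \eqref{Sign}, which is positive exactly when $\alpha<3$.

The resulting dissipation vanishes on every Dirac mass, so it does not force condensation by itself. We use it to control the losses in a growth lemma for the mass near the origin. The exponential growth of this mass is the mechanism of \cite{EV1,EV2,ST2}. The cutoff $(1-x/r)_+^2$ comes from the work of Lu and Cai \cite{Lu2,CL}, and a weighted sum over dyadic scales of logarithms of localized masses was used by Luo and Liu \cite{LL1}.

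\section{The Settings}

Throughout, $\omega(k)=\omega(|k|)$ satisfies one of the following assumptions.
\begin{itemize}
\item[(A)] $\omega$ is continuous and convex on $[0,\infty)$, with $\omega(0)=0$. On $(0,\infty)$ it is $C^1$, $\omega'>0$, and $\mho=|k|/\omega'(|k|)$ is nondecreasing.
\item[(B)] $\omega=|k|^\alpha$ with $2<\alpha<3$.
\end{itemize}

\begin{remark}
Assumption (A) is that of \cite{ST2}, without the power-like bounds imposed there on $\omega$ and $\mho$. It allows $|k|^\alpha$ for $1\le\alpha\le2$, the Bogoliubov relation $\sqrt{|k|^2+|k|^4}$, and $\sqrt{1+|k|^2}-1$.
\end{remark}

We use the frequency $x=\omega(|k|)$ as the variable. Let $\kappa$ be the inverse function of $\omega$, so that $\mho(x)=\kappa(x)\kappa'(x)$. Put $\rho=\kappa\mho$ on $(0,\infty)$ and $\rho=0$ on $(-\infty,0]$. The unknown is $F=\rho f$, regarded as a measure $F_t$ on $[0,\infty)$. Up to a factor $4\pi$, the mass and the energy are
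\[
\mathscr M=\int\mathrm dF_0,\qquad\mathscr E=\int x\dd F_0 .
\]

For $0\le a\le b\le c$ we always write
\[
h=b-a,\qquad u=c-b,\qquad\text{so that}\quad c-h=a+u .
\]
For a test function $\varphi$, define
\begin{align*}
\Delta_1&=\varphi(a)+\varphi(c+h)-\varphi(b)-\varphi(c),& R_1&=\frac{\mho(c+h)}{\kappa(b)\kappa(c)},\\
\Delta_2&=\varphi(a)+\varphi(c)-\varphi(b)-\varphi(c-h),& R_2&=\frac{\mho(c-h)}{\kappa(b)\kappa(c)},\\
\Delta_3&=\varphi(a-u)+\varphi(c)-\varphi(a)-\varphi(b),& R_3&=\frac{\rho(a-u)}{\kappa(a)\kappa(b)\kappa(c)},
\end{align*}
and
\begin{equation}\label{Kernel}
K_\varphi(a,b,c)=R_1\Delta_1-R_2\Delta_2+R_3\Delta_3 .
\end{equation}
The third term is omitted if $u\ge a$, the second is omitted if $a=u=0$, and $K_\varphi=0$ if $b=0$. By Lemma \ref{Lemma:Kernel} below, these are the values given by continuity. We extend $K_\varphi$ to a symmetric function on $[0,\infty)^3$.

After the angular integration in \cite[Section 3.2]{ST2}, equation \eqref{4wave} says that $\frac{\mathrm d}{\mathrm dt}\int\varphi\dd F_t$ is a positive constant times
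\[
\iiint_{x_4>0}\frac{\mho(x_4)\min_{1\le i\le4}\kappa(x_i)}{\kappa(x_1)\kappa(x_2)\kappa(x_3)}
\,[\varphi(x_3)+\varphi(x_4)-\varphi(x_1)-\varphi(x_2)]\dd F_t^{\otimes3},
\]
where $x_4=x_1+x_2-x_3$. The three terms of \eqref{Kernel} correspond to $x_3=a,b,c$. We absorb the constant into the unit of time.

\begin{definition}
A global weak solution of \eqref{4wave} is a narrowly continuous family $(F_t)_{t\ge0}$ of nonnegative measures on $[0,\infty)$, with mass $\mathscr M$ and energy $\mathscr E$, such that for all $\varphi\in C_c^2([0,\infty))$ and $t\ge0$,
\begin{equation}\label{Weak}
\int\varphi\dd F_t=\int\varphi\dd F_0+\int_0^t\iiint K_\varphi\dd F_s^{\otimes3}\dd s .
\end{equation}
\end{definition}

This is the formulation used in the proofs of \cite{ST2}, stated for measures so that an atom at the origin makes sense. For $\omega=|k|^2$ it is the formulation with interacting condensate of \cite{EV2}.

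The mass of the condensate, the set of non-condensation times and the first condensation time are
\[
n(t)=F_t(\{0\}),\qquad\digamma=\{t\ge0:\ n(t)=0\},\qquad T_0=\sup\{T\ge0:\ [0,T)\subset\digamma\}.
\]
The function $n$ is upper semicontinuous, hence measurable. Lebesgue measure is denoted by $|\cdot|$.

Let us recall the main theorem of \cite{ST2}, which concerns a subclass of (A). Its first part gives $T_0<\infty$ when, for a sufficiently small $r_0$,
\begin{equation}\label{STHyp}
F_0([0,r_0])\ge\mathscr C_F^*\qquad\text{and}\qquad F_0([0,r])\ge C_{ini}r^{c_{ini}}\quad\text{for }0<r<r_0 .
\end{equation}
Its second part bounds the measure of the set of those $t\in\digamma$ at which $F_t$ is spread out over a given interval.

For $0<q<1$ and $R>0$, we set
\[
\mathscr H_q(R)=1+\int_0^1s^{q-1}\ln\frac{\mathscr M}{F_0([0,sR])}\dd s .
\]
This quantity is nonincreasing in $q$, and its finiteness does not depend on $R$. Our result is the following.

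\begin{theorem}\label{Theorem:Main}
Assume \textup{(A)} or \textup{(B)}, and let $F_0$ be a nonnegative measure with $0<\mathscr M,\mathscr E<\infty$. Then a global weak solution exists. Suppose in addition that one of the following holds:
\begin{itemize}
\item[(I)] $F_0$ has a nonzero absolutely continuous part;
\item[(II)] $\mathscr H_q(1)<\infty$ for some $q\in(0,1)$.
\end{itemize}
Then every global weak solution has the following properties.
\begin{itemize}
\item[(i)] $T_0\le|\digamma|<\infty$. Under \textup{(II)},
\begin{equation}\label{Main1}
|\digamma|\le C\,\frac{\mathscr E}{\mathscr M^3}\,\mathscr H_q(\mathscr E/\mathscr M).
\end{equation}
\item[(ii)] For $0<s<\infty$,
\[
\int_0^\infty(\mathscr M-n(t))^s\dd t<\infty\quad\text{if and only if}\quad s>2 .
\]
\item[(iii)] In case \textup{(A)}, $n(t)$ is nondecreasing and tends to $\mathscr M$. If moreover \textup{(II)} holds, then for every $R>0$,
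\begin{equation}\label{Main2}
T_0\le C\,\frac{R\,\mathscr H_q(R)}{F_0([0,R])^2}.
\end{equation}
\end{itemize}
The constant $C$ depends only on $q$ in case \textup{(A)}, and only on $q$ and $\alpha$ in case \textup{(B)}.
\end{theorem}

\begin{remark}
Every nonzero radial function $f_0\ge0$ of finite mass and energy satisfies (I). It may be small, smooth and supported far from the origin. In particular, no nonzero global weak solution remains in $L^1(\mathbb R^3)$ for all times.

The second inequality in \eqref{STHyp} alone implies (II). If both inequalities hold, for any $r_0$, then in case (A) the bound \eqref{Main2} gives
\[
T_0\le\frac{C\,r_0}{(\mathscr C_F^*)^2}\Big(1+c_{ini}+\ln\frac{\mathscr M}{C_{ini}r_0^{c_{ini}}}\Big).
\]
For data satisfying (I) or (II), part (i) also excludes a possibility left open in \cite{ST2}: that the solution spends an infinite amount of time without a condensate, concentrated near positive frequencies.
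\end{remark}

\begin{remark}\label{Rem:Open}
Some hypothesis is needed for singular measures. Every Dirac mass is stationary, and the pulsating solutions of \cite{EV2} never condense.

Two questions remain open. First, in case (B) we do not prove that $\digamma$ is bounded. Second, we prove nothing for $\alpha\ge3$. In that range $\rho$ no longer tends to zero at the origin, $K_\varphi$ is in general discontinuous, and the integral \eqref{Sign} is not positive. This suggests that $3$ is the true threshold for condensation, but it does not prove it.
\end{remark}

Below, the constants in $\lesssim$ and $\gtrsim$ depend only on $\alpha$ in case (B), and on the parameters $q$ and $\nu$ when these are present.

\section{The collision operator}

\subsection{Bounds on the kernel}

In both cases (A) and (B), the function $\rho$ is continuous and nondecreasing on $\mathbb R$, and
\begin{equation}\label{Struct}
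\begin{gathered}
\kappa\ \text{ and }\ x^{1/3}\mho\ \text{ are nondecreasing},\\
\kappa/x\ \text{ and }\ \mho/x\ \text{ are nonincreasing},\qquad
\tfrac13\kappa^2\le x\mho\le\kappa^2 .
\end{gathered}
\end{equation}
The first line is immediate. The second follows from the concavity of $\kappa$ and the identities $\mho/x=(\kappa/x)\kappa'$ and $\kappa(x)^2=2\int_0^x\mho$.

We also record that
\begin{equation}\label{Second}
\begin{aligned}
\Delta_1-\Delta_2&=\varphi(c+h)+\varphi(c-h)-2\varphi(c),\\
\Delta_3-\Delta_2&=\varphi(a+u)+\varphi(a-u)-2\varphi(a).
\end{aligned}
\end{equation}
For convex $\varphi$ we have $\Delta_1\ge\Delta_2\ge0$ and $\Delta_3\ge0$. In case (A) we also have $R_1\ge R_2$, and therefore $K_\varphi\ge0$.

Let $\mathscr T$ be the set of $\varphi\in C^1([0,\infty))$ with bounded derivative. Let $K_\varphi^N$ be obtained from \eqref{Kernel} by replacing each $R_i$ with $\min\{R_i,N\}$.

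\begin{lemma}\label{Lemma:Kernel}
Let $\varphi\in\mathscr T$. Then $|K_\varphi|,|K^N_\varphi|\le8\|\varphi'\|_\infty$. The function $K_\varphi$ is continuous on $[0,\infty)^3$, and $K_\varphi^N\to K_\varphi$ locally uniformly as $N\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{Struct} and the monotonicity of $\rho$,
\begin{gather*}
R_1\le\frac{2\kappa(c)}{c\,\kappa(b)}\le\frac2b,\qquad
R_2\le\frac{\kappa(a+u)^2}{(a+u)\kappa(b)\kappa(c)}\le\frac1{\min\{b,a+u\}},\\
R_3\le\frac{\kappa(a)^2}{a\,\kappa(b)\kappa(c)}\le\frac1a .
\end{gather*}
Let $\varpi$ be the oscillation of $\varphi'$ on $[0,2c]$. Then $|\Delta_1|\le h\varpi$, $|\Delta_2|\le\min\{h,u\}\varpi$ and $|\Delta_3|\le u\varpi$. Hence $|K_\varphi|,|K_\varphi^N|\le4\varpi\le8\|\varphi'\|_\infty$.

The $R_i$ are continuous where $b>0$ and $a+u>0$, and $R_3$ vanishes for $u\ge a$. So it remains to examine three kinds of points.

Near $(0,0,0)$, both kernels are small because $\varpi\to0$.

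Near $(0,b_0,b_0)$ with $b_0>0$, the rate $R_1$ is continuous. The other two terms, truncated or not, are each bounded by $\varpi\,\kappa(a+u)^2/\kappa(b)^2$, which tends to zero.

Near $(0,0,c_0)$ with $c_0>0$, the third term is absent, and both kernels are bounded by
\[
R_1|\Delta_1-\Delta_2|+|R_1-R_2||\Delta_2| .
\]
This tends to zero, since $R_1h\le2$, $\Delta_1-\Delta_2=o(h)$ by \eqref{Second}, and $R_2/R_1\to1$.
\end{proof}

\subsection{Global solutions and scaling}

The following construction is the standard one of \cite{Lu1,EV2}.

\begin{proposition}\label{Propo:Exist}
Every nonnegative measure $F_0$ of finite mass and energy is the initial value of a global weak solution. Every global weak solution satisfies \eqref{Weak} for all $\varphi\in\mathscr T$. For such $\varphi$, the function $t\mapsto\int\varphi\dd F_t$ is $C^1$ and
\begin{equation}\label{Lip}
\Big|\frac{\mathrm d}{\mathrm dt}\int\varphi\dd F_t\Big|\le8\|\varphi'\|_\infty\min\big\{\mathscr M^3,\ 3\mathscr M(\mathscr M-n(t))^2\big\}.
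\end{equation}
\end{proposition}

\begin{proof}
Any $\varphi\in\mathscr T$ is a limit in $C^1_{loc}$ of functions in $C_c^2$ with uniformly bounded derivatives. By Lemma \ref{Lemma:Kernel} and dominated convergence, \eqref{Weak} extends to $\mathscr T$ as soon as the mass and the energy are bounded. The same lemma gives the $C^1$ regularity and \eqref{Lip}, since $K_\varphi$ vanishes when two of its arguments do.

For existence, we first replace $K_\varphi$ by $K^N_\varphi$. The map $\varphi\mapsto K^N_\varphi(a,b,c)$ is a signed measure on $[0,2c]$. Its total variation is at most $12N$, and it is bounded below by $-2N(\delta_a+\delta_b+\delta_c)$. The truncated equation is thus an ordinary differential equation $\partial_tF=\mathfrak C_N[F]$, with a bounded cubic right-hand side, in the space of measures with norm $\int(1+x)\dd|F|$. Moreover,
\[
\mathfrak C_N[F]+6N\Big(\int\mathrm dF\Big)^2F\ge0\qquad\text{for }F\ge0 .
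\]
Picard iteration for $e^{\lambda t}F_t$, with $\lambda$ large, gives a nonnegative local solution $F^N$. It conserves mass and energy, because $K^N_\varphi=0$ for affine $\varphi$. Hence it is global.

The measures $F_t^N$ are tight and satisfy \eqref{Lip}. By the theorems of Prokhorov and Arzel\`a--Ascoli, a subsequence converges narrowly for every $t$. The limit $F_t$ is narrowly continuous, with mass $\mathscr M$ and energy at most $\mathscr E$. Lemma \ref{Lemma:Kernel} allows us to pass to the limit in \eqref{Weak}. Finally, the test function $\varphi(x)=x$ shows that the energy equals $\mathscr E$.
\end{proof}

For $R>0$, the measures
\begin{equation}\label{Scaling}
\widetilde F_t(E)=\mathscr M^{-1}F_{Rt/\mathscr M^2}(RE)
\end{equation}
form a solution for $\widetilde\kappa(x)=\kappa(Rx)/\kappa(R)$, with mass $1$ and energy $\mathscr E/(R\mathscr M)$. This transformation preserves the class (A), and $\widetilde\kappa=\kappa$ in case (B).

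\section{A uniform in time estimate for \texorpdfstring{$2<\alpha<3$}{2<alpha<3}}

In this section we assume (B), and we put
\[
\theta=1/\alpha\in(\tfrac13,\tfrac12),\qquad\sigma=1-2\theta\in(0,\tfrac13).
\]
Thus $\kappa=x^\theta$ and $\mho=\theta x^{-\sigma}$. Fix $a\ge0$. For $a<b\le c$, define
\[
\Gamma_\varphi=(bc)^{-\theta}\big[(c+h)^{-\sigma}\Delta_1-(c-h)^{-\sigma}\Delta_2\big],
\qquad\tau=\frac bc,\qquad\epsilon=\frac ab,\qquad\eta=1-\epsilon,
\]
with the same convention as in \eqref{Kernel} when $a=u=0$. We extend these four functions symmetrically to all $(b,c)\in(a,\infty)^2$.

For convex $\varphi$ the third term of \eqref{Kernel} is nonnegative, and the first two vanish when $a=b$. Hence, for convex $\varphi\in\mathscr T$ and every finite measure $F\ge0$,
\begin{equation}\label{Freeze}
\iiint K_\varphi\dd F^{\otimes3}\ge3\theta\int\mathrm dF(a)\iint_{(a,\infty)^2}\Gamma_\varphi\dd F^{\otimes2}.
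\end{equation}

\subsection{The test function \texorpdfstring{$x\ln x$}{x ln x}}

Let $\varphi_0(x)=x\ln x$. The $\Delta_i$ vanish on affine functions, so $\Gamma_{\varphi_0}$ is homogeneous of degree zero in $(a,b,c)$. To compute it, take $c=1$. Then $b=\tau$, $h=\eta\tau$, and
\[
\varphi_0(b)-\varphi_0(a)=h\big(\ln\tau+\ell(\epsilon)\big),\qquad\ell(\epsilon)=\frac{\epsilon\ln(1/\epsilon)}{1-\epsilon}.
\]
The function $\ell$ is increasing on $[0,1)$, with $\ell(0)=0$. Define $A_p$ and $B_p$ by
\begin{align*}
(1+h)^{1-\sigma}\ln(1+h)+(1-h)^{1-\sigma}\ln(1-h)&=\sum_{p\ge1}A_ph^{2p},\\
h\big[(1-h)^{-\sigma}-(1+h)^{-\sigma}\big]&=\sum_{p\ge1}B_ph^{2p}.
\end{align*}
With $\lambda_p=2p-\theta$, we obtain
\begin{equation}\label{Series}
\Gamma_{\varphi_0}=\sum_{p\ge1}\eta^{2p}\tau^{\lambda_p}\big[A_p+B_p\ell(\epsilon)+B_p\ln\tau\big].
\end{equation}
The binomial series and its derivative with respect to the exponent give
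\[
B_p=\frac{2\sigma(\sigma+1)\cdots(\sigma+2p-2)}{(2p-1)!},\qquad
A_p=\frac{B_p}{2p}\Big[(1-\sigma)\sum_{j=0}^{2p-2}\frac1{j+\sigma}-1\Big].
\]
In particular, $A_1=1-2\sigma$ and $B_1=2\sigma$. For $p\ge2$ the bracket is at least $\frac23(3+\frac34)-1=\frac32$, whereas $2p/\lambda_p\le\frac87$. Thus the numbers $d_p=A_p/\lambda_p-B_p/\lambda_p^2$ satisfy
\begin{equation}\label{dp}
0\le d_p\le A_p/\lambda_p\qquad\text{for }p\ge2 .
\end{equation}

All the $A_p$ are positive, so $\sum_pA_p=2^{1-\sigma}\ln2$ by monotone convergence. This shows that \eqref{Series} also holds in the extreme case $a=0$, $b=c$. For $p\ge2$ we have $B_p\tau^{\lambda_p}|\ln\tau|\le B_p/\lambda_p\le A_p$. This justifies the termwise integrations below.

\begin{lemma}\label{Lemma:Scalar}
There is $\gamma_0=\gamma_0(\alpha)>0$ such that, for all $\epsilon\in[0,1)$,
\[
\Theta(\epsilon):=\sum_{p\ge1}d_p(1-\epsilon)^{2p-2}+\frac{B_1}{\lambda_1}\ell(\epsilon)\ge\gamma_0 .
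\]
\end{lemma}

\begin{proof}
{\it Step 1: The value at $\epsilon=0$.} Let $S(s)=-s\ln s-(1-s)\ln(1-s)$. For $a=0$,
\[
\Gamma_{\varphi_0}=\tau^{-\theta}\Big[(1+\tau)^{2\theta}S\Big(\frac\tau{1+\tau}\Big)-(1-\tau)^{2\theta-1}S(\tau)\Big],
\]
and \eqref{Series} gives $\Theta(0)=\int_0^1\Gamma_{\varphi_0}\dd\tau/\tau$. We substitute $s=\tau/(1+\tau)$ in the first term and $s=\tau$ in the second. This yields
\[
\Theta(0)=\int_0^{1/2}\frac{S(s)\dd s}{(s(1-s))^{1+\theta}}-\int_0^1\frac{S(s)(1-s)^{3\theta}\dd s}{(s(1-s))^{1+\theta}} .
\]
By the symmetry $s\mapsto1-s$,
\begin{equation}\label{Sign}
\Theta(0)=\frac12\int_0^1\frac{S(s)}{(s(1-s))^{1+\theta}}\Big[1-s^{3/\alpha}-(1-s)^{3/\alpha}\Big]\dd s .
\end{equation}
This is positive because $\alpha<3$.

{\it Step 2: General $\epsilon$.} We have $\lambda_1=(3+\sigma)/2<5/3$ and
\[
\lambda_1d_1=1-2\sigma-\frac{4\sigma}{3+\sigma}.
\]
This expression is decreasing in $\sigma$. It equals $\frac2{55}$ at $\sigma=\frac3{10}$ and $-\frac1{15}$ at $\sigma=\frac13$. We use \eqref{dp} in each of the following cases.

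If $\sigma\le\frac3{10}$, then $\lambda_1\Theta\ge\frac2{55}$.

If $\sigma>\frac3{10}$ and $\epsilon\ge e^{-3}$, then $B_1>\frac35$ and $\ell(\epsilon)\ge3e^{-3}>\frac17$. Hence $\lambda_1\Theta\ge-\frac1{15}+\frac3{35}=\frac2{105}$.

If $\sigma>\frac3{10}$ and $\epsilon<e^{-3}$, then $\ell(\epsilon)\ge3\epsilon$, so $B_1\ell(\epsilon)/\lambda_1\ge\frac{27}{25}\epsilon$. On the other hand,
\[
\sum_{p\ge2}d_p\big[1-(1-\epsilon)^{2p-2}\big]\le\epsilon\sum_{p\ge2}(2p-2)d_p\le\epsilon\sum_{p\ge2}A_p\le\Big(2\ln2-\frac13\Big)\epsilon .
\]
Since $2\ln2-\frac13<1.06<\frac{27}{25}$, we get $\Theta(\epsilon)\ge\Theta(0)>0$.
\end{proof}

By \eqref{Series}, $\Gamma_{\varphi_0}$ is negative for small $\tau$. Nevertheless, its integral has a sign.

\begin{lemma}\label{Lemma:Positive}
For every $a\ge0$ and every finite measure $\mu\ge0$ on $(a,\infty)$,
\[
\iint\Gamma_{\varphi_0}\dd\mu^{\otimes2}\ge\gamma_0\iint\eta^2\tau\dd\mu^{\otimes2}.
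\]
\end{lemma}

\begin{proof}
For $\lambda>0$, put $Q_p(\lambda)=\lambda\iint\eta^{2p}\tau^\lambda\dd\mu^{\otimes2}$. Let $E_z=\{x>a:(1-a/x)^{2p}>z\}$. For all $b,c>a$,
\[
\eta^{2p}=\int_0^1\mathbf 1_{E_z}(b)\mathbf 1_{E_z}(c)\dd z,\qquad
\lambda\tau^\lambda=\frac1\pi\int_{\mathbb R}\frac{\lambda^2}{\lambda^2+\xi^2}\,b^{i\xi}c^{-i\xi}\dd\xi .
\]
Therefore
\[
Q_p(\lambda)=\frac1\pi\int_0^1\int_{\mathbb R}\frac{\lambda^2}{\lambda^2+\xi^2}\Big|\int_{E_z}x^{i\xi}\dd\mu(x)\Big|^2\dd\xi\dd z,
\]
which is nondecreasing in $\lambda$. The inequality $Q_p'(\lambda)\ge0$ reads
\[
\iint\eta^{2p}\tau^\lambda\ln\tau\dd\mu^{\otimes2}\ge-\lambda^{-2}Q_p(\lambda).
\]
We insert this in \eqref{Series} and discard the nonnegative terms $B_p\ell(\epsilon)$ for $p\ge2$:
\[
\iint\Gamma_{\varphi_0}\dd\mu^{\otimes2}\ge\sum_{p\ge1}d_pQ_p(\lambda_p)+B_1\iint\ell(\epsilon)\eta^2\tau^{\lambda_1}\dd\mu^{\otimes2}.
\]
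By \eqref{dp}, $d_pQ_p(\lambda_p)\ge d_pQ_p(\lambda_1)$ for every $p\ge1$. The right-hand side is thus at least
\[
\lambda_1\iint\Theta(\epsilon)\eta^2\tau^{\lambda_1}\dd\mu^{\otimes2}\ge\gamma_0Q_1(\lambda_1)\ge\gamma_0Q_1(1).\qedhere
\]
\end{proof}

\subsection{A decreasing moment}

The estimate of Lemma \ref{Lemma:Positive} survives if $\varphi_0''$ is multiplied by a slowly varying weight.

\begin{lemma}\label{Lemma:Perturb}
Let $0<\nu\le\frac18$, and let $w>0$ satisfy $|\ln(w(x)/w(y))|\le\nu|\ln(x/y)|$ for $x,y>0$. Let $\varphi$ be continuous on $[0,\infty)$, with $\varphi''(x)=w(x)/x$ for $x>0$. Then
\[
\bigg|\frac{\Gamma_\varphi}{\sqrt{w(b)w(c)}}-\Gamma_{\varphi_0}\bigg|\le C_0\,\nu\,\eta^2\tau
\]
for a universal constant $C_0$.
\end{lemma}

\begin{proof}
All constants in this proof are universal. By scaling, we may take $c=1$. The left-hand side is $|\Gamma_\psi|$, where $\psi=\varphi/\sqrt{w(\tau)w(1)}-\varphi_0$. Since $e^{\nu y}-1\le8\nu e^{y/8}$ for $y\ge0$,
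\[
|\psi''(x)|\le\frac{e^{\nu(|\ln x|+|\ln\tau|)}-1}x\le C\nu\,\tau^{-1/8}x^{-9/8}\qquad\text{for }0<x\le2 .
\]
We claim that any continuous function on $[0,2]$ whose second derivative is bounded in absolute value by $x^{-9/8}$ satisfies
\begin{equation}\label{Claim}
|\Delta_1-\Delta_2|+\big[(1-h)^{-\sigma}-(1+h)^{-\sigma}\big]|\Delta_2|\le Ch^2\tau^{-1/8}.
\end{equation}
As $h=\eta\tau$, this gives $|\Gamma_\psi|\le C\nu\eta^2\tau^{7/4-\theta}\le C\nu\eta^2\tau$, as required.

By \eqref{Second},
\[
|\Delta_1-\Delta_2|\le\int_{-h}^h(h-|s|)(1+s)^{-9/8}\dd s\le Ch^2 .
\]
Here, for $h>\frac12$, we used $h-|s|\le1+s$. Next,
\[
|\Delta_2|\le\int_a^b\int_0^u(x+s)^{-9/8}\dd s\dd x\le C\min\{h\tau^{-1/8},u^{7/8}\}.
\]
If $h\le\frac12$, the bracket in \eqref{Claim} is at most $Ch$, and we use the first bound on $\Delta_2$. If $h>\frac12$, the bracket is at most $u^{-\sigma}$, and the second bound gives $Cu^{7/8-\sigma}\le4Ch^2$. This proves \eqref{Claim}.
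\end{proof}

We fix $\nu_0=\min\{1/8,\gamma_0/(2C_0)\}$. For $j\in\mathbb Z$, we define
\begin{gather*}
I_j=(2^j,2^{j+1}],\qquad m_j(t)=F_t(I_j),\\
P_j(t)=\int\mathrm dF_t(a)\int_{I_j}\Big(1-\frac ab\Big)_+^2\dd F_t(b),\qquad
\mathscr D_\nu(t)=\sum_{j\in\mathbb Z}2^{-j\nu}P_j(t)^2 .
\end{gather*}
The notations $I_j$ and $m_j$ will also be used in case (A). The contribution of $a=0$ shows that
\begin{equation}\label{Pj}
P_j\ge n\,m_j .
\end{equation}

\begin{proposition}\label{Propo:Moment}
Assume \textup{(B)}, and let $0<\nu\le\nu_0$. For every global weak solution, $\int x^{1-\nu}\dd F_t$ is nonincreasing in $t$. If $\mathscr M=\mathscr E=1$, then
\[
\int_0^\infty\mathscr D_\nu(t)\dd t\lesssim1 .
\]
\end{proposition}

\begin{proof}
For $\delta>0$, let
\[
w_\delta(x)=x^{-\nu}\min\{1,x/\delta\}^{2\nu},\qquad
\psi_\delta(x)=-\int_0^\infty\min\{x,y\}\,w_\delta(y)\frac{\mathrm dy}y .
\]
Then $\psi_\delta\in\mathscr T$ is convex, $\psi_\delta''=w_\delta/x$, and $w_\delta$ is bounded. We combine \eqref{Freeze} with Lemma \ref{Lemma:Perturb} and with Lemma \ref{Lemma:Positive}, applied to the restriction of $\sqrt{w_\delta}\,F_t$ to $(a,\infty)$. This gives
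\[
\frac{\mathrm d}{\mathrm dt}\int\psi_\delta\dd F_t\ge\frac{\gamma_0}2\int\mathrm dF_t(a)\iint_{(a,\infty)^2}\eta^2\tau\sqrt{w_\delta(b)w_\delta(c)}\dd F_t^{\otimes2}.
\]
As $\delta\downarrow0$, $w_\delta$ increases to $x^{-\nu}$ and $-\psi_\delta$ increases to $x^{1-\nu}/(\nu(1-\nu))$. We integrate in time and use monotone convergence. We find that the moment is nonincreasing, and that
\[
\int_0^\infty\mathrm dt\int\mathrm dF_t(a)\iint_{(a,\infty)^2}\eta^2\tau(bc)^{-\nu/2}\dd F_t^{\otimes2}
\lesssim\int x^{1-\nu}\dd F_0\le\mathscr M^\nu\mathscr E^{1-\nu}.
\]
For $b,c\in I_j\cap(a,\infty)$, the integrand is $\gtrsim2^{-j\nu}(1-a/b)^2(1-a/c)^2$. We keep only these pairs. If $\mathscr M=1$, the Cauchy--Schwarz inequality in $a$ shows that the left-hand side is $\gtrsim\int_0^\infty\mathscr D_\nu\dd t$.
\end{proof}

\section{Condensation times}

From now on, both (A) and (B) are allowed, and $F$ is a global weak solution with $\mathscr M=1$. We set
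\[
\phi_r(x)=\Big(1-\frac xr\Big)_+^2,\qquad\Phi_j(t)=\int\phi_{2^j}\dd F_t\in[0,1].
\]
The function $\phi_r$ is convex and belongs to $\mathscr T$.

\subsection{Growth lemmas}

In case (B), for $0<b\le c$, let
\[
\Lambda_r(b,c)=(bc)^{-\theta}\,\mathbf 1_{r<2c}\times
\begin{cases}r^{-\sigma}(u/r)^{1/2}&\text{if }c\le2b,\\ b\,c^{-1-\sigma}&\text{if }c>2b.\end{cases}
\]
For each fixed $r$, this function is bounded.

\begin{lemma}[Growth lemma]\label{Lemma:Growth}
There is a universal constant $\gamma>0$ such that, for all $j\in\mathbb Z$,
\begin{equation}\label{Growth}
\Phi_j'\ge\big(\gamma\,2^{-j}m_j^2-L_j\big)\Phi_j .
\end{equation}
Here $L_j=0$ in case \textup{(A)}, and $L_j=C\iint_{0<b\le c}\Lambda_{2^j}\dd F_t^{\otimes2}$ with $C=C(\alpha)$ in case \textup{(B)}.
\end{lemma}

\begin{proof}
Let $r=2^j$ and $\phi=\phi_r$. For $b>0$, write
\[
\kappa(b)\kappa(c)K_\phi=\mho(c+h)\Delta_1-J,\qquad J=\mho(a+u)\Delta_2-\frac{\rho(a-u)}{\kappa(a)}\Delta_3 .
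\]
Put $g=(1-a/r)_+$, so that $\phi(a)=g^2$. Since $\phi$ is convex and nonincreasing,
\begin{equation}\label{D2}
0\le\Delta_2\le\phi(a)-\phi(a+u)\le\min\{g^2,\,2gu/r\}.
\end{equation}

{\it Step 1: Small jumps.} We show that, with a universal constant,
\begin{equation}\label{J}
J\le C\,\mho(r)(u/r)^{1/2}g^2\qquad\text{if }u\le r/4 .
\end{equation}
If $a\ge r$ or $u=0$, then $\Delta_2=0$ and $J\le0$. So let $a<r$ and $u>0$.

If $a\le r/2$, then $g\ge\frac12$ and $\Delta_2\le4g^2u/r$. Also $\mho(a+u)\le(r/u)^{1/3}\mho(r)$ by \eqref{Struct}. Hence \eqref{J} holds.

If $r/2<a<r$, then $u\le a/2$, and \eqref{Struct} gives
\[
\mho(a+u)\le\Big(1+\frac ua\Big)\mho(a),\qquad\frac{\rho(a-u)}{\kappa(a)}\ge\Big(1-\frac ua\Big)^2\mho(a).
\]
Since $\phi(a-u)=(g+u/r)^2$ and $\phi(a+u)\ge g^2-2gu/r$, the identity \eqref{Second} yields $\Delta_3\ge\Delta_2+(u/r)^2$. Therefore
\[
J\le\mho(a)\Big[\frac{3u}a\Delta_2-\frac{u^2}{4r^2}\Big]
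\le\mho(a)\frac{u^2}{r^2}\Big[12g-\frac14\Big]\le144\,\mho(a)\frac{u^2}{r^2}g^2 .
\]
As $\mho(a)\le2^{1/3}\mho(r)$, this proves \eqref{J}.

{\it Step 2: The gain.} Let $a\le r<b\le c\le2r$. Then $\Delta_1=g^2$, and by \eqref{Struct},
\[
\mho(c+h)\ge4^{-1/3}\mho(r),\qquad\kappa(b)\kappa(c)\le12\,r\,\mho(r).
\]
By \eqref{J}, there is a universal integer $N_*\ge4$ such that $K_\phi\ge\phi(a)/(24r)$ whenever $u\le r/N_*$. Divide $I_j$ into $N_*$ equal intervals. By the Cauchy--Schwarz inequality, the pairs of points of $I_j$ at distance at most $r/N_*$ have $F_t^{\otimes2}$-measure at least $m_j^2/N_*$. The corresponding triples thus contribute at least $\gamma r^{-1}m_j^2\Phi_j$ to $\Phi_j'$.

{\it Step 3: The loss.} In case (A) we have $K_\phi\ge0$, and the proof is complete. In case (B) it suffices to show that
\begin{equation}\label{Loss}
K_\phi\ge-C\,\phi(a)\Lambda_r(b,c)\qquad\text{for }b>0 .
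\end{equation}
We may assume $u>0$, since otherwise $K_\phi\ge0$.

If $r\ge2c$, then $\phi$ is quadratic on $[0,2c]$. Hence $\Delta_1=2h(h+u)/r^2$ and $\Delta_2=2hu/r^2$. Moreover,
\[
\frac{R_2}{R_1}=\Big(1+\frac{2h}{a+u}\Big)^\sigma\le1+\frac hu ,
\]
and so $K_\phi\ge0$.

If $r<2c$ and $c\le2b$, then \eqref{Loss} follows from \eqref{J} when $u\le r/4$. When $u>r/4$, it follows from $J\le u^{-\sigma}g^2$.

If $r<2c$ and $c>2b$, then $h\le b<c/2$. Using $\Delta_1\ge\Delta_2$ and \eqref{D2}, we get
\[
(bc)^\theta K_\phi\ge-[\mho(c-h)-\mho(c+h)]\,g^2\ge-C\,b\,c^{-1-\sigma}g^2 .
\]
This proves \eqref{Loss}.
\end{proof}

We now control the losses by the dissipation of Proposition \ref{Propo:Moment}. In case (B), set $q_0=1-\nu_0/16$ and $\mathscr D=\mathscr D_{\nu_0}$. In case (A), set $q_0=1/2$ and $\mathscr D=0$. For $q\in[q_0,1)$, define
\[
H=\sum_{j\le1}2^{jq}\ln\frac1{\Phi_j},\qquad X=\sum_{j\le1}2^{j(q-1)}m_j^2,\qquad\mathscr L=\sum_{j\le1}2^{jq}L_j .
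\]
These are functions of time with values in $[0,\infty]$.

\begin{lemma}\label{Lemma:Loss}
At every time, $\mathscr L\lesssim\mathscr D^{1/8}$ and $n^2\mathscr L\lesssim\mathscr D$.
\end{lemma}

\begin{proof}
Only case (B) needs a proof. Note that $q-\sigma-\frac12>\frac18$. Summing geometric series, we find
\[
\sum_{j\le1}2^{jq}\Lambda_{2^j}(b,c)\lesssim
\begin{cases}(1-b/c)^{1/2}\,c^{1/2-2\theta}\min\{1,c\}^{q-\sigma-1/2}&\text{if }c\le2b,\\
(b/c)^{1-\theta}\,c^{-1}\min\{1,c\}^q&\text{if }c>2b.\end{cases}
\]
Let $\beta_j=2^{j(q-1)}$ for $j\le0$ and $\beta_j=2^{-j/6}$ for $j>0$. Since $\sigma+2\theta=1$ and $\frac13<\theta<\frac12$, it follows that
\[
\mathscr L\lesssim\sum_{j\in\mathbb Z}\beta_j\iint_{0<b\le c,\ c\in I_j}\Big(1-\frac bc\Big)^{1/2}\Big(\frac bc\Big)^{1/2}\dd F_t^{\otimes2}.
\]
By H\"older's inequality, the double integral is at most $P_j^{1/4}\le2^{j\nu_0/8}\mathscr D^{1/8}$. The series $\sum_j\beta_j2^{j\nu_0/8}$ converges, because $q\ge q_0$ and $\nu_0\le\frac18$. This gives the first bound.

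For the second, we use $\beta_j\le2^{-j\nu_0}$ and Young's inequality for convolutions:
\[
\mathscr L\lesssim\sum_{i\le j}2^{(i-j)/2}\,\big(2^{-i\nu_0/2}m_i\big)\big(2^{-j\nu_0/2}m_j\big)\lesssim\sum_j2^{-j\nu_0}m_j^2 .
\]
We conclude by \eqref{Pj}.
\end{proof}

\subsection{A lower bound near the origin}

To use the growth lemma, we need a time at which $H$ is finite. Under (II), this is the initial time. Indeed, $\Phi_j(0)\ge\frac14F_0([0,s])$ for $2^{j-2}\le s\le2^{j-1}$, and so
\begin{equation}\label{H0}
H(0)\lesssim\mathscr H_q(1).
\end{equation}
Under (I), we carry mass towards the origin along an arithmetic progression. This is a quantitative form of the spreading of the support studied in \cite{EV2,ST1}. We write $B(x,\varrho)=[x-\varrho,x+\varrho]$.

\begin{lemma}\label{Lemma:Step}
For every $L\ge1$ there is $\gamma_L>0$ with the following property. Let $0<\varrho,\mu\le1$, and let $z<y<x\le L$ satisfy $x-y=y-z\ge10\varrho$ and $z\ge8\varrho$. Suppose that $F_t(B(x,\varrho))\ge\mu$ and $F_t(B(y,\varrho))\ge\mu$. Then, for some $t'\in[t,t+\varrho]$,
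\[
\min\big\{F_{t'}(B(y,8\varrho)),\,F_{t'}(B(z,8\varrho))\big\}\ge\gamma_L\varrho^3\mu^4 .
\]
\end{lemma}

\begin{proof}
Let $I=[t,t+\varrho\mu/32]$. We apply \eqref{Lip} to cutoff functions with derivative at most $2/\varrho$. This shows that $B(x,2\varrho)$ and $B(y,2\varrho)$ have $F_s$-measure at least $\mu/2$ for all $s\in I$.

Take a $C^1$ function $\varphi$ with $\mathbf 1_{B(z,6\varrho)}\le\varphi\le\mathbf 1_{B(z,7\varrho)}$ and $|\varphi'|\le2/\varrho$. If none of $a,b,c$ lies in $B(z,7\varrho)$, then each of the three terms of \eqref{Kernel}, with its sign, is nonnegative. This is the case when $a,b\in B(y,2\varrho)$ and $c\in B(x,2\varrho)$. For such triples $a-u=a+b-c\in B(z,6\varrho)$, and \eqref{Struct} gives
\[
K_\varphi\ge R_3\ge\frac{\rho(2\varrho)}{\kappa(2L)^3}\ge\frac{\varrho^2}{6L^3}.
\]
For the triples that meet $B(z,7\varrho)$, we use $|K_\varphi|\le16/\varrho$. With $\Sigma=\sup_{s\in I}F_s(B(z,8\varrho))$, we obtain
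\[
\frac{\mathrm d}{\mathrm ds}\int\varphi\dd F_s\ge\frac{\varrho^2\mu^3}{48L^3}-\frac{48\,\Sigma}\varrho\qquad\text{on }I .
\]
Integration over $I$ gives $\frac52\Sigma\ge\varrho^3\mu^4/(1536L^3)$. It remains to choose $t'\in I$ with $F_{t'}(B(z,8\varrho))\ge\Sigma/2$.
\end{proof}

\begin{proposition}\label{Propo:Seed}
If $\mathscr M=\mathscr E=1$ and \textup{(I)} holds, then $H(1)<\infty$.
\end{proposition}

\begin{proof}
By the Lebesgue differentiation theorem, there is $L\ge1$ such that the closed set
\[
E=\{x\in[1/L,L]:\ F_0(B(x,\varrho))\ge\varrho/L\ \text{ for all }0<\varrho\le1/L\}
\]
has positive measure. Choose an interval $U\subset[1/L,L]$ with $|E\cap U|>\frac34|U|$. Fix an integer $N\ge2$ so large that $(2-1/N)|E\cap U|>|U|+L/N$.

Let $0<r\le1/(LN)$. The set $E\cap U$ and its image under $x\mapsto x-(x-r/4)/N$ lie in a common interval of length $|U|+L/N$. By the choice of $N$, they intersect. Hence there is a decreasing arithmetic progression
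\[
x_0>x_1>\dots>x_N=r/4\qquad\text{with }x_0,x_1\in E .
\]
Its step is at least $r/2$. Put
\[
\varrho_i=8^{i-N}r,\qquad\mu_0=\varrho_0/L,\qquad\mu_{i+1}=\gamma_L\varrho_i^3\mu_i^4 .
\]
For $i\le N-2$ we have $\varrho_i\le r/64$. We can therefore apply Lemma \ref{Lemma:Step} successively to $(x_i,x_{i+1},x_{i+2})$, with parameters $\varrho_i,\mu_i$, for $i=0,\dots,N-2$. We obtain a time $t_r\in[0,1]$ such that
\[
\int\phi_r\dd F_{t_r}\ge\tfrac14F_{t_r}(B(r/4,r/8))\ge\tfrac14\mu_{N-1}\ge r^{C_1}.
\]
Here $C_1$ depends on $L$ and $N$, but not on $r$.

Now take $r=2^j$ and integrate \eqref{Growth} from $t_r$ to $1$. For all sufficiently negative $j$,
\[
\ln\frac1{\Phi_j(1)}\le C_1|j|+\int_0^1L_j\dd t .
\]
The finitely many other terms of $H(1)$ are finite, since $\Phi_j$ is nondecreasing in $j$. Finally, $\int_0^1\mathscr L\dd t<\infty$ by Lemma \ref{Lemma:Loss} and Proposition \ref{Propo:Moment}. Hence $H(1)<\infty$.
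\end{proof}

\section{Proof of Theorem \ref{Theorem:Main}}

Existence was proved in Proposition \ref{Propo:Exist}. Since $\mathscr H_q$ is nonincreasing in $q$, we may assume $q\ge q_0$ under (II). If only (I) holds, we take $q=q_0$.

For (i) and (ii), we apply \eqref{Scaling} with $R=\mathscr E/\mathscr M$. Then $\mathscr M=\mathscr E=1$, and the unit of time corresponds to $\mathscr E/\mathscr M^3$ in the original variables. Let $t_1=0$ under (II), and $t_1=1$ otherwise. By \eqref{H0} or Proposition \ref{Propo:Seed}, $H(t_1)<\infty$.

Each $L_j$ is bounded, so by \eqref{Growth} each $\Phi_j$ stays positive after $t_1$. We divide \eqref{Growth} by $\Phi_j$, integrate in time, and sum with the weights $2^{jq}$. This gives
\begin{equation}\label{Master}
\gamma\int_{t_1}^TX\dd t\le H(t_1)+\int_{t_1}^T\mathscr L\dd t\qquad\text{for all }T\ge t_1 .
\end{equation}
Since $q<1$, the Cauchy--Schwarz inequality also gives
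\begin{equation}\label{X}
F_t((0,4])^2\lesssim X(t).
\end{equation}

{\it Proof of (i).} Let $\mathscr S=\{t\ge t_1:\ n(t)<1/2\}$. The energy bound gives $F_t((4,\infty))\le1/4$. Hence $F_t((0,4])\ge1/4$ on $\mathscr S$. By \eqref{X}, $\gamma X\ge2\gamma_1$ on $\mathscr S$, for some $\gamma_1=\gamma_1(q)>0$.

We use the first bound of Lemma \ref{Lemma:Loss} and Young's inequality on $\mathscr S$, and the second bound outside $\mathscr S$. We get
\[
\mathscr L\le\gamma_1\mathbf 1_{\mathscr S}+C\mathscr D\qquad\text{on }[t_1,\infty).
\]
Then \eqref{Master} yields
\[
\gamma_1\,|\mathscr S\cap[t_1,T]|\le H(t_1)+C\int_0^\infty\mathscr D\dd t .
\]
The last integral is zero in case (A), and is bounded by Proposition \ref{Propo:Moment} in case (B). Letting $T\to\infty$, we find
\[
|\mathscr S|\lesssim1+H(t_1)<\infty .
\]
Since $\digamma\subset[0,t_1]\cup\mathscr S$, this proves $|\digamma|<\infty$. Together with \eqref{H0}, it also proves \eqref{Main1}.

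{\it Proof of (ii).} Write $\mathscr N=1-n$ and $Y_\nu=\sum_{j\in\mathbb Z}2^{-j\nu}m_j^2$. We claim that, for all small $\nu>0$,
\begin{equation}\label{Y}
\int_{[t_1,\infty)\setminus\mathscr S}Y_\nu\dd t<\infty .
\end{equation}
In case (B), this follows from \eqref{Pj} and Proposition \ref{Propo:Moment}. In case (A), \eqref{Growth} gives
\[
\gamma\int_{t_1}^\infty m_j^2\dd t\le2^j\ln\frac1{\Phi_j(t_1)} .
\]
For $j\ge2$ the right-hand side is at most $4$, because $\Phi_j\ge1-2^{1-j}$. If $\nu\le1-q$, the terms with $j\le1$ are controlled by $H(t_1)$. This proves \eqref{Y}.

For every $R>0$, the Cauchy--Schwarz inequality and the energy bound give
\[
\mathscr N\le CR^{\nu/2}Y_\nu^{1/2}+1/R .
\]
When $\mathscr N>0$, the choice $R=2/\mathscr N$ yields $\mathscr N^{2+\nu}\lesssim Y_\nu$. Recall that $\mathscr N\le1$ and $|\mathscr S|<\infty$. Since $\nu$ is arbitrarily small, $\int_0^\infty\mathscr N^s\dd t<\infty$ for every $s>2$.

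For the converse, it is enough to exclude $s=2$. Suppose that $\int_0^\infty\mathscr N^2\dd t<\infty$. Then $\mathscr N(T_i)\to0$ along some sequence $T_i\to\infty$. Let $\varphi(x)=R(1-e^{-x/R})$. We have $|\varphi'|\le1$ and $\int\varphi\dd F_{T_i}\le R\mathscr N(T_i)\to0$. Hence \eqref{Lip} gives
\[
\int\varphi\dd F_T\le24\int_T^\infty\mathscr N^2\dd t\qquad\text{for all }T\ge0 .
\]
As $R\to\infty$, the left-hand side tends to $\mathscr E=1$. This is a contradiction for large $T$.

{\it Proof of (iii).} In case (A), each $\Phi_j$ is nondecreasing in time, and so is $n=\lim_{j\to-\infty}\Phi_j$. By (ii), $n(t)\to\mathscr M$.

To prove \eqref{Main2}, we apply \eqref{Scaling} to the original solution with the given $R$. We may thus assume $\mathscr M=R=1$. The estimates \eqref{H0}, \eqref{Master} and \eqref{X} do not use the value of the energy, and here $t_1=0$ and $\mathscr L=0$. For $t<T_0$,
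\[
F_t((0,4])\ge\Phi_1(t)\ge\Phi_1(0)\ge\tfrac14F_0([0,1]).
\]
Hence $T_0\,F_0([0,1])^2\lesssim H(0)\lesssim\mathscr H_q(1)$. In the original variables, this is \eqref{Main2}. \qed

\begin{thebibliography}{99}

\bibitem{CL}
S.~Cai and X.~Lu.
\newblock Convergence and non-convergence to Bose--Einstein condensation.
\newblock {\em arXiv:2501.10073}, 2025.

\bibitem{EV1}
M.~Escobedo and J.~J.~L. Vel\'azquez.
\newblock Finite time blow-up and condensation for the bosonic Nordheim equation.
\newblock {\em Invent. Math.}, 200(3):761--847, 2015.

\bibitem{EV2}
M.~Escobedo and J.~J.~L. Vel\'azquez.
\newblock On the theory of weak turbulence for the nonlinear Schr\"odinger equation.
\newblock {\em Mem. Amer. Math. Soc.}, 238(1124), 2015.

\bibitem{GIT}
P.~Germain, A.~D. Ionescu, and M.-B. Tran.
\newblock Optimal local well-posedness theory for the kinetic wave equation.
\newblock {\em J. Funct. Anal.}, 279(4):108570, 2020.

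\bibitem{Lu1}
X.~Lu.
\newblock On isotropic distributional solutions to the Boltzmann equation for Bose--Einstein particles.
\newblock {\em J. Stat. Phys.}, 116:1597--1649, 2004.

\bibitem{Lu2}
X.~Lu.
\newblock The Boltzmann equation for Bose--Einstein particles: condensation in finite time.
\newblock {\em J. Stat. Phys.}, 150:1138--1176, 2013.

\bibitem{LL1}
S.~Luo and J.-G. Liu.
\newblock Bose--Einstein condensation without an initial low-energy concentration assumption.
\newblock {\em arXiv:2609.01436}, 2026.

\bibitem{LL2}
S.~Luo and J.-G. Liu.
\newblock Condensation and non-condensation in the quasilinear 4-wave kinetic equation.
\newblock {\em arXiv:2610.25207}, 2026.

\bibitem{Naz}
S.~Nazarenko.
\newblock {\em Wave turbulence}, volume 825 of {\em Lecture Notes in Physics}.
\newblock Springer, 2011.

\bibitem{ST2}
G.~Staffilani and M.-B. Tran.
\newblock Condensation and non-condensation times for 4-wave kinetic equations.
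\newblock {\em arXiv:2407.18533}, 2024.

\bibitem{ST1}
G.~Staffilani and M.-B. Tran.
\newblock On the energy transfer towards large values of wavenumbers for solutions of 4-wave kinetic equations.
\newblock {\em arXiv:2407.18508}, 2024.

\bibitem{ZLF}
V.~E. Zakharov, V.~S. L'vov, and G.~Falkovich.
\newblock {\em Kolmogorov spectra of turbulence I: Wave turbulence}.
\newblock Springer, 1992.

\bibitem{Zhu}
X.~Zhu.
\newblock Sharp decay thresholds in weighted $L^\infty$ for wave kinetic equations with power-law dispersion.
\newblock {\em arXiv:2607.14892}, 2026.

\end{thebibliography}

\end{document}
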